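# The degenerate complex Monge–Ampère equation with the optimal exponent: a global Laplacian estimate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb C^n$ be strictly pseudoconvex, with boundary and boundary values of class $C^{3,1}$. We prove that the solution of $\det(u_{a\bar b})=f\ge0$ has bounded complex Hessian up to the boundary whenever $f^{1/(n-1)}\in C^{1,1}(\overline\Omega)$. The exponent is optimal.

## 1. Introduction

Let $n\ge2$ and let $\Omega\subset\mathbb C^n$ be a bounded strictly pseudoconvex domain. Consider the Dirichlet problem for a plurisubharmonic (psh) function $u$:
$$
\det(u_{a\bar b})=f\ge 0\ \text{ in }\Omega,\qquad u=\varphi\ \text{ on }\partial\Omega. \tag{1.1}
$$
For continuous data there is a unique continuous solution [BT]. It is smooth on $\overline\Omega$ when the data are smooth and $f>0$ on $\overline\Omega$ [CKNS].

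**Previous results.** When $f$ may vanish, the basic theorem is Krylov's [K]: for $C^{3,1}$ boundary and boundary values, $f^{1/n}\in C^{1,1}$ implies $u\in C^{1,1}(\overline\Omega)$. An analytic proof is given in [DP2]. For the *real* Monge–Ampère equation, Guan, Trudinger and Wang [GTW] improved the exponent to $1/(n-1)$. Examples of Wang [W] and Pliś [Pl] exclude larger exponents in the real and complex cases.

Whether the exponent in Krylov's theorem can be improved to $1/(n-1)$ is asked explicitly in [DP1]; see also the introduction of [DPZ]. With this exponent, the following was known.

- On closed Kähler manifolds, Błocki [B] bounded the Laplacian. Dinew, Pliś and Zhang [DPZ] extended this to complex Hessian equations.
- For (1.1) with *constant* boundary values, there are results of Pliś (see [DP1]) and Picard [Pi] under additional assumptions.
- The preprint [DP1] allows nonconstant boundary values, under an additional hypothesis involving an auxiliary function with the same boundary values.

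We prove the Laplacian estimate with no additional assumptions.

**Theorem 1.** *Let $\partial\Omega\in C^{3,1}$, $\varphi\in C^{3,1}(\partial\Omega)$, $f\ge0$ and $f^{1/(n-1)}\in C^{1,1}(\overline\Omega)$. Then the solution of (1.1) satisfies*
$$
0\le (u_{a\bar b})\le C\,I\quad\text{in }\Omega .
$$
*Hence $u\in W^{2,q}(\Omega)\cap C^{1,\alpha}(\overline\Omega)$ for all $q<\infty$ and $\alpha<1$. Moreover*
$$
|\nabla u(z)-\nabla u(p)|\le C|z-p|\qquad(z\in\overline\Omega,\ p\in\partial\Omega). \tag{1.2}
$$
*The constant $C$ depends only on $\Omega$, $\|\varphi\|_{C^{3,1}}$ and $\|f^{1/(n-1)}\|_{C^{1,1}(\overline\Omega)}$.*

Nothing is assumed about the zero set of $f$, and $f^{1/(n-1)}$ need not have a nonnegative $C^{1,1}$ extension beyond $\overline\Omega$. In $\mathbb C^2$ the theorem covers every nonnegative $f\in C^{1,1}(\overline\Omega)$. The Laplacian bound fails for every larger exponent (Section 7).

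This settles the question for the complex Hessian, which is the "almost $C^{1,1}$" regularity of [B, DPZ], and for the full real Hessian at boundary points. We do not claim a bound for the pure derivatives $u_{ab}$ in the interior.

**Method.** We use the main idea of the Pogorelov estimates of Jiao and Jiao [JJ] for real degenerate equations, which has its roots in [G, B]. Put $g=f^{1/(n-1)}$. In a weighted maximum principle, a gradient inequality for nonnegative functions reduces all errors to $C/g$. A Newton–Maclaurin inequality then absorbs $C/g$, provided a second derivative is large.

At the boundary we must instead control second derivatives that may be arbitrarily *small*. We therefore apply the Newton–Maclaurin inequality in a metric stretched in the complex normal direction. The resulting scale-invariant estimate (Proposition 8) makes anisotropic blow-ups compact. The rescaling and the induction over tangential eigenvalues are modelled on [GTW]. Convexity, which is essential there, is replaced by Proposition 8 and a Liouville theorem on the Siegel domain (Theorem 9). For a different use of blow-up and a Liouville theorem for maximal functions, see [DK].

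## 2. Global estimates

Write $\Omega=\{\psi>0\}$, where $\psi$ is $C^{3,1}$ near $\overline\Omega$, $(-\psi_{a\bar b})\ge I$, and $\nabla\psi\ne0$ on $\partial\Omega$. Extend $\varphi$ to a $C^{3,1}$ function near $\overline\Omega$.

It suffices to prove a priori estimates for smooth data with $g=f^{1/(n-1)}>0$ on $\overline\Omega$, so that $u\in C^\infty(\overline\Omega)$. The constants $c,C>0$ must be *controlled*. This means that they depend only on $n$, the diameter, $C^4$ bounds for $\psi$ and $\varphi$ on a neighbourhood of fixed size, a lower bound for $|\nabla\psi|$ on $\partial\Omega$, and $\|g\|_{C^2(\overline\Omega)}$.

Indeed, mollify $\psi,\varphi,g$ at scale $\varepsilon$, subtract a large multiple of $\varepsilon$ from $\psi$, and add $\varepsilon$ to $g$. This gives smooth problems with uniform bounds on domains exhausting $\Omega$. By the uniform $C^1$ estimate below and [BT], their solutions converge to $u$, and the estimates pass to the limit.

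Put
$$
L=u^{a\bar b}\partial_a\partial_{\bar b},\qquad \mathcal T=\sum_a u^{a\bar a},\qquad \|\theta\|^2=u^{a\bar b}\theta_a\overline{\theta_b},\qquad M=1+\max_{\overline\Omega}\Delta u .
$$
For a $(1,0)$-form $\theta$ we have $|\theta_a|^2\le u_{a\bar a}\|\theta\|^2$ and $\|\theta\|^2\le\mathcal T|\theta|^2$. Since $g\le C$,
$$
\mathcal T\ge nf^{-1/n}\ge c\,g^{-1/2}\ge c'. \tag{2.1}
$$

**Lemma 2.** *Let $\eta=u_{1\bar1}$ and $Y=\partial_1\log\eta$. For every $\kappa\ge0$,*
$$
\mathcal T+\kappa u^{n\bar n}\ge \frac{((1+\kappa)\eta)^{1/(n-1)}}{g}. \tag{2.2}
$$
*Moreover,*
$$
\eta L\log\eta\ge-\frac Cg-\frac{2|g_1||Y|}{g}+\frac{|Y|^2}{n-1}. \tag{2.3}
$$

*Proof.* Divide the last row and column of $(u_{a\bar b})$ by $\sqrt{1+\kappa}$. The resulting matrix $A$ has $\det A=f/(1+\kappa)$ and $\lambda_{\max}(A)\ge\eta$. Now (2.2) follows from
$$
\operatorname{tr}A^{-1}\ge(n-1)(\lambda_{\max}/\det A)^{1/(n-1)} .
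$$

For (2.3), let $B_{a\bar b}$ be the components of $\partial_1(u_{a\bar b})$ in a basis that is orthonormal for $(u_{a\bar b})$ at the given point and begins with $\eta^{-1/2}\partial_1$. Differentiating the equation gives
$$
\operatorname{tr}B=(n-1)g_1/g,\qquad L\eta=(\log f)_{1\bar1}+\sum|B_{a\bar b}|^2 .
$$
Also $B_{1\bar1}=Y$ and $\sum_a|B_{a\bar1}|^2=\|\partial\eta\|^2/\eta$. Keeping the diagonal terms with $a\ge2$, we get
$$
\eta L\log\eta\ge(n-1)\Big(\frac{g_{1\bar1}}g-\frac{|g_1|^2}{g^2}\Big)+\frac1{n-1}\Big|(n-1)\frac{g_1}g-Y\Big|^2 .
$$
Expanding the square gives (2.3). ∎

**Lemma 3.** *Let $G(x,d)\ge0$ have controlled $C^2$ norm on a half-box $\{|x|\le r,\ 0\le d\le r\}$ of controlled size. On the half-box of half the size,*
$$
|\nabla_xG|\le C\sqrt G,\qquad G_d\ge-C\sqrt G,\qquad d\,G_d^2\le CG .
$$

*Proof.* Apply Taylor's formula and $G\ge0$ after a step in a direction in which $G$ decreases. For the first inequality take a step of length $c|\nabla_xG|$. If $G_d<0$, increase $d$ by $c|G_d|$; this gives $G_d^2\le CG$. If $G_d>0$, decrease $d$ by $\tau=c\,d\,G_d\le d$; this gives $0\le G-\tau G_d+C\tau^2\le G-\tau G_d/2$. ∎

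Flattening the boundary, and using the first inequality in the interior, we obtain $\psi|\nabla g|^2\le Cg$ in $\Omega$.

**Lemma 4.** *We have $|u|+|\nabla u|\le C$ and $M\le C(1+\max_{\partial\Omega}\Delta u)$.*

*Proof.* Comparison gives $|u-\varphi|\le C\psi$, so $|\nabla u|\le C$ on $\partial\Omega$. For a real unit vector $\xi$,
$$
Lu_\xi=(n-1)\frac{g_\xi}{g}\ge-\frac{C}{\sqrt{\psi g}},\qquad L(-\sqrt\psi)\ge\frac{\mathcal T}{2\sqrt\psi}\ge\frac{c}{\sqrt{\psi g}} .
$$
So $u_\xi-C\sqrt\psi$ attains its maximum on $\partial\Omega$.

At an interior maximum of $\log\eta+|z|^2$ we have $|Y|\le C$. Then Lemma 2 gives
$$
0\ge\eta L\log\eta+\eta\mathcal T\ge(\eta^{n/(n-1)}-C)/g,
$$
so $\eta\le C$ there. The same argument applies to every $u_{a\bar a}$. ∎

## 3. Estimates at a boundary point

### Normal coordinates

Near a boundary point we use holomorphic coordinates $z=(z',w)$ centred at that point, with $w=z_n=s+it$. Put $x=(z',t)\in\mathbb R^{2n-1}$. Indices $j,k,l$ run from $1$ to $n-1$, and $\alpha$ labels the real coordinates $x_\alpha$.

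Give $z',\bar z'$ weight 1 and $t$ weight 2. Write $O_4$ for a function of $x$ with controlled $C^4$ norm whose Taylor expansion at $0$ has no monomial of weight at most 3. Such a function is $O(|z'|^4+t^2)$.

We can choose the coordinates so that locally
$$
\Omega=\{s>\rho(x)\},\qquad \rho=|z'|^2+O_4,\qquad \rho_{tt}(0)\ge2 .
$$
This is a standard normalization. An affine change and a substitution $w\mapsto w-Q_2(z')$ reduce the terms of weight 2 to $|z'|^2$. The terms of weight 3 have the form
$$
t\operatorname{Re}\ell(z')+\operatorname{Re}Q_3(z')+2\operatorname{Re}\sum\bar z_kR_k(z'),
$$
where $\ell,R_k,Q_3$ are holomorphic of degrees $1,2,3$. The substitution $w\mapsto w+iw\ell-Q_3$ removes the first two terms and modifies the $R_k$. Then $z_k\mapsto z_k+R_k$ removes the third. Finally $w\mapsto w-Cw^2$ gives $\rho_{tt}(0)\ge2$.

These changes are controlled and multiply $g$ by a controlled positive smooth factor. So (2.1)–(2.3) hold in the new coordinates, with $|\nabla u|\le C$ and $u_{a\bar a}\le CM$.

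Let $\phi(x)=u(z',\rho(x)+it)$. Subtract from $u$ its affine part at $0$, and then the real part of a holomorphic polynomial with monomials of types $z'z'$, $z'z'z'$ and $wz'$. The coefficients are controlled. After a unitary change in $z'$ we obtain
$$
u(0)=0,\qquad\nabla u(0)=0,\qquad \phi=H(z')+\operatorname{Re}P(z')+O_4 .
$$
Here $P$ is a polynomial of bidegree $(2,1)$, and
$$
H=\sum\mu_k|z_k|^2,\qquad u_{k\bar l}(0)=\mu_k\delta_{kl},\qquad C\ge\mu_1\ge\dots\ge\mu_{n-1}>0 .
$$

We work in $\Omega_0=\Omega\cap B_{r_0}$. The controlled radius $r_0<1$ is so small that $D^2\rho\ge I$ and $|\nabla\rho|\le1/2$ for $|x|\le r_0$. With $d=s-\rho(x)$,
$$
Ld\le-c\mathcal T,\qquad Ls=0,\qquad s\ge d+\tfrac12|x|^2 .
$$
In particular $s\ge c$ on the spherical part of $\partial\Omega_0$.

The fields $D_\alpha=\partial_{x_\alpha}+\rho_{x_\alpha}\partial_s$ and $\partial_s$ are the coordinate fields of the chart $(x,d)$. By Lemma 3,
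$$
|D_\alpha g|\le C\sqrt g,\qquad d\,g_s^2\le Cg,\qquad Lu_s=(n-1)g_s/g\ge-C\mathcal T. \tag{3.1}
$$

### First derivatives

Put $\sigma^\alpha=D_\alpha(u-\phi)$, and write $\sigma$ for the one with $x_\alpha=t$. These functions vanish on $\partial\Omega$. Since $u_t=\sigma+\phi_t-\rho_tu_s$,
$$
2u_w=(1+i\rho_t)u_s-i(\sigma+\phi_t). \tag{3.2}
$$
Differentiating the equation gives
$$
L\sigma^\alpha=D_\alpha\log f+u_sL\rho_{x_\alpha}-L\phi_{x_\alpha}+2\operatorname{Re}\big(u^{a\bar b}(\rho_{x_\alpha})_a\,u_{s\bar b}\big).
$$
Compute $u_{s\bar b}$ from (3.2) and use $u^{a\bar b}u_{w\bar b}=\delta_{an}$. With $e=|D^3\rho|+|D^3\phi|+|\nabla\rho_t|+|\nabla\phi_t|$, we obtain
$$
|L\sigma^\alpha|\le|D_\alpha\log f|+Ce\,(1+|u_s|)(1+\mathcal T)+C\sqrt{\mathcal T}\,\|\partial\sigma\| . \tag{3.3}
$$
In (3.3), $C$ depends only on $n$ and $\sup|D^2\rho|$, so the inequality can also be used after rescaling. By (2.1) and (3.1),
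$$
|L\sigma^\alpha|\le C\mathcal T+C\sqrt{\mathcal T}\,\|\partial\sigma\|. \tag{3.4}
$$

Let $\nu(x)$ be the boundary value of $u_s$. Note that $\nu_{x_\alpha}=\partial_s\sigma^\alpha$ on $\partial\Omega$.

**Lemma 5.** *After a controlled decrease of $r_0$, we have $|\sigma^\alpha|\le Cd$ and $|u_s-\nu(x)|\le CMd$ in $\Omega_0$.*

*Proof.* For the first bound we follow [CKNS]. By (3.4), $L(\pm\sigma^\alpha+\sigma^2)\ge-C\mathcal T$. For $|x_0|\le r_0/2$ and controlled $A\gg B\gg1$, the maximum principle gives
$$
\pm\sigma^\alpha+\sigma^2\le Ad+B|x-x_0|^2 .
$$
Take $x=x_0$.

For the second bound, fix a point $(z',w_0)$ and let $d_0$ and $\theta$ be the values of $d$ and $\rho_t$ there. On the disc $|w-w_0|\le d_0/2$, which lies in $\Omega$, consider $F=2(1-i\theta)u_w$. We have $|F_{\bar w}|\le CM$. Also
$$
-\operatorname{Im}F=\sigma+\phi_t+(\theta-\rho_t)u_s
$$
has oscillation at most $Cd_0$. By the Cauchy transform, $F$ is within $CMd_0$ of a holomorphic function. The imaginary part of that function has oscillation at most $CMd_0$. Hence $|F(w_0)-F(w_0-d_0/4)|\le CMd_0$, and the same bound holds for $u_s$. Sum over the heights $(3/4)^md_0$, $m\ge0$. ∎

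### Tangential second derivatives

The fields $Z_k=\partial_k+2\rho_k(1+i\rho_t)^{-1}\partial_w$ satisfy $Z_kd=0$. Write $F[k,l]=F_{a\bar b}Z_k^a\overline{Z_l^b}$. Since $u-\phi$ vanishes on $\{d=0\}$,
$$
u[k,l]=\phi[k,l]-\nu\,\rho[k,l]\quad\text{on }\partial\Omega. \tag{3.5}
$$
The functions $\phi[k,l]$ and $\rho[k,l]$ have controlled $C^2$ norms, and $\rho[k,k]\ge c$.

**Lemma 6.** *At every boundary point, $f(0)\le C\mu_1\cdots\mu_{n-1}$.*

*Proof.* We use Trudinger's extremal point argument [T]. In the original coordinates, let $\mathcal D$ be the determinant of $(u_{a\bar b})$ restricted to the complex tangent space. It suffices to bound $K=\max_{\partial\Omega}g/\mathcal D^{1/(n-1)}$.

Assume $K\ge1$ and take normal coordinates at a maximum point. On the boundary,
$$
\det(u[k,l])^{1/(n-1)}\ge\tilde g(x)/K,
$$
with equality at $0$. Here $\tilde g$ is $g$ times a positive factor, and $\|\tilde g\|_{C^2}\le C$.

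Put $\lambda_k=(\mu_1\cdots\mu_{n-1})^{1/(n-1)}/((n-1)\mu_k)$, so that $\sum\lambda_k\ge1$. The arithmetic–geometric mean and Hadamard inequalities give $\sum\lambda_ku[k,k]\ge\tilde g/K$, again with equality at $0$. By (3.5),
$$
\nu\le h:=\frac{\sum\lambda_k\phi[k,k]-\tilde g/K}{\sum\lambda_k\rho[k,k]},\qquad \nu(0)=h(0),\qquad\|h\|_{C^2}\le C .
$$
By (3.1) and the maximum principle, $u_s\le h+C(d+s)$ in $\Omega_0$. Hence $u_{ss}(0)\le C$. Since $u_{tt}(0)=\phi_{tt}(0)$, we get $u_{w\bar w}(0)\le C$. Hadamard's inequality gives $f(0)\le C\prod\mu_k$ at this point, and so $K\le C$. ∎

**Lemma 7.** $|P(z')|\le C|z'|^2\sqrt{H(z')}$.

*Proof.* Fix a unit vector $\xi\in\mathbb C^{n-1}$ and a small $\lambda\in\mathbb C\setminus\{0\}$. Intersect $\Omega_0$ with the complex line $\zeta\mapsto(\zeta\xi,2\bar\lambda\zeta)$. On this slice $|\zeta|^2/2\le s=\bar\lambda\zeta+\lambda\bar\zeta$, so $|\zeta|\le4|\lambda|$. For $|\lambda|\le c$ the boundary of the slice therefore lies in $\partial\Omega$.

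On that boundary $|\zeta|^4+t^2\le C|w|^2\le C|\lambda|^2s$. Consequently
$$
|\zeta|^2=s+O(|\lambda|^2s),\qquad \zeta|\zeta|^2=\bar\lambda\zeta^2+\lambda s+O(|\lambda|^2s).
$$
Since $P(\zeta\xi)=P(\xi)\zeta|\zeta|^2$, it follows that
$$
u\le\operatorname{Re}\big(P(\xi)\bar\lambda\zeta^2\big)+\big(H(\xi)+\operatorname{Re}(P(\xi)\lambda)+C|\lambda|^2\big)s
$$
on the boundary of the slice. By subharmonicity this also holds inside. Take $\zeta=\varepsilon\lambda$ with $\varepsilon\downarrow0$. As $\nabla u(0)=0$, we get
$$
H(\xi)+\operatorname{Re}(P(\xi)\lambda)+C|\lambda|^2\ge0 .
$$
Now choose $\lambda=-c\overline{P(\xi)}$. ∎

## 4. A scale-invariant Pogorelov-type estimate

**Proposition 8.** *For $k<n$,*
$$
u_{k\bar k}\le C\big(\mu_k+|\phi_{k\bar k}|+|u_s|+Ms\big)\quad\text{in }\Omega_0 .
$$

*Proof.* The ordering of the $\mu_k$ plays no role here. So take $k=1$, and put $\mu=\mu_1$ and $\eta=u_{1\bar1}$.

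**The weight.** We build it from the boundary identity (3.5). (A weight of this kind appears in Lyu's work [L] on the real 2-Hessian equation.) Let $h=\phi[1,1]/\rho[1,1]$. Since $\phi_{1t}(0)=\rho_{1t}(0)=0$,
$$
\phi[1,1]=\phi_{1\bar1}+O(|x|^2),\qquad \rho[1,1]=\rho_{1\bar1}+O(|x|^2).
$$
Thus $h_1(0)=P(1,0,\dots,0)$, and Lemma 7 gives
$$
|h|\le C(|\phi_{1\bar1}|+s),\qquad |h_1|\le C(\sqrt\mu+\sqrt s). \tag{4.1}
$$

Put $\Theta=\sigma^2/d$ and $E=\partial\sigma-(\sigma/d)\,\partial d$. By Lemma 5 and (3.4), $0\le\Theta\le Cd$ and
$$
L\Theta=\frac{2\|E\|^2}d+\frac{2\sigma}dL\sigma-\frac{\sigma^2}{d^2}Ld\ge\frac{\|E\|^2}d-C\mathcal T .
$$
Let $\beta_0=h-u_s-\Theta+A(d+s)$. For a large controlled $A$, we have $L\beta_0\le-\|E\|^2/d$ by (3.1), and $\beta_0\ge0$ on the spherical part of $\partial\Omega_0$. On the graph part, $\beta_0\ge u[1,1]/\rho[1,1]>0$ by (3.5). So $\beta_0\ge0$ in $\Omega_0$. Define
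$$
\beta_1=\beta_0+\mu+M(d+s),\qquad\beta_2=\beta_1+Ms,\qquad\beta=\sqrt{\beta_1\beta_2}.
$$
Then $\mu+Ms\le\beta_1\le\beta\le\beta_2\le2\beta_1$. By (4.1), it suffices to bound $\Lambda=\max_{\overline\Omega_0}\eta/\beta$.

On the graph part of $\partial\Omega_0$ we have $\eta\le2u[1,1]+CM|x|^2\le C\beta$. On the spherical part, $\eta\le CM\le C\beta$. So assume that $\Lambda\ge1$ and that the maximum is attained at an interior point. We compute at that point.

**Upper bound for $\eta L\log\eta$.** Since $\beta_2-\beta_1=Ms$,
$$
\|\partial\beta_1\|^2+\|\partial\beta_2\|^2\ge M^2u^{n\bar n}/8 .
$$
Therefore
$$
\eta L\log\eta\le\eta L\log\beta\le-c\Lambda\Big(\frac{\|E\|^2}d+M\Big(\mathcal T+\frac M\beta u^{n\bar n}\Big)\Big).
$$
Apply (2.2) with $\kappa=M/\beta$. Although $\eta$ may be tiny, $\kappa\eta=M\Lambda\ge1$. Hence, for a controlled $c_0>0$,
$$
\eta L\log\eta\le-c_0\Lambda\Big(\frac{\|E\|^2}d+\frac1g\Big). \tag{4.2}
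$$

**Lower bound.** We have $|d_1|\le C\sqrt s$, and so $|\sigma_1|+|\Theta_1|\le C(|E_1|+\sqrt s)$. Applying $\partial_{\bar1}$ to (3.2) gives
$$
|u_{s1}|=|u_{s\bar1}|\le C(|u_{w\bar1}|+|\sigma_1|+|x|)\le C(\sqrt{M\eta}+|E_1|+\sqrt s).
$$
Now use (4.1), $|E_1|\le\sqrt\eta\,\|E\|$ and $\mu+Ms\le\eta$. We get
$$
|\partial_1\beta_1|+|\partial_1\beta_2|\le C\sqrt\eta\,(\|E\|+\sqrt M).
$$
At the maximum, $Y=\partial_1\log\eta=\partial_1\log\beta$. Since $s\le\beta/M$,
$$
\sqrt s\,|Y|\le C\sqrt\Lambda\,(\|E\|+1).
$$

By (3.1), $|g_1|\le C\sqrt g+C\sqrt s\,|g_s|$. Insert this in (2.3), and absorb $C|Y|/\sqrt g$ using the term $|Y|^2/(n-1)$. This gives
$$
\begin{aligned}
\eta L\log\eta&\ge-\frac Cg-C\sqrt\Lambda\,\frac{|g_s|}g(\|E\|+1)\\
&\ge-\frac{C\sqrt\Lambda}g-c_0\Lambda\frac{\|E\|^2}d-C\frac{d\,g_s^2}{g^2}.
\end{aligned}
$$
Finally $d\,g_s^2\le Cg$ by (3.1). Comparing with (4.2) yields $c_0\Lambda\le C\sqrt\Lambda$. ∎

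## 5. A Liouville theorem

A continuous psh function $V$ with vanishing Monge–Ampère measure is *maximal* [BT]. That is, for every relatively compact open set $D$ and every $v$ that is psh in $D$ and continuous on $\overline D$, the function $v-V$ attains its maximum over $\overline D$ on $\partial D$.

In this section $m\ge1$, $w=s+it$, and
$$
S=\{(y,w)\in\mathbb C^m\times\mathbb C:\ d:=s-|y|^2>0\}.
$$
Constants may depend on $V$.

**Theorem 9.** *Let $V\in C^1(\overline S)$ be psh and maximal in $S$ and independent of $t$, with $|\nabla V|\le C(1+s)^3$. Suppose that $V=Q(y)$ on $\partial S$ for a Hermitian form $Q\ge0$, and that $V_s(0)=0$. Then $V-Q$ is a nonnegative function of $d$ alone.*

*Proof.* We use the following maximum principle. Let $X$ be a holomorphic vector field and $h$ a pluriharmonic function, both defined near $\overline S$.

> (MP) If $\operatorname{Re}XV+h\le0$ on $\partial S$ and outside a compact subset of $\overline S$, then $\operatorname{Re}XV+h\le0$ in $S$.

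To see this, note that $V(z+\varepsilon X(z))+2\varepsilon h(z)$ is psh on any $D\Subset S$ for small $\varepsilon>0$. Its difference with $V$ therefore attains its maximum on $\partial D$. Divide by $2\varepsilon$ and let $\varepsilon\to0$.

Choose $a\ge0$ with $Q\le a|y|^2$. The maximum principle on the balls $\{w=\text{const}\}$ gives $V\le as$. Being psh and independent of $t$, $V$ is convex in $s$. So $V_s\le a$ and $V(0,s)\ge0$. Thus $N=(a+1)s-V$ is concave in $s$ and satisfies
$$
N\ge s,\qquad 1\le N_s\le N/d,\qquad N(0,s)\le(a+1)s. \tag{5.1}
$$

**Step 1: a gradient estimate.** On $\partial S$ we have $V_{y_k}=Q_{y_k}-V_s\bar y_k$, so $|V_{y_k}|\le C_1|y|N_s$ there. For $\theta\in\mathbb R$ and $\varepsilon>0$ let
$$
F=e^{i\theta}(1+w)^{-1/2}(1+\varepsilon w)^{-3}.
$$
Then $|F||y|\le1$, and $FV_{y_k}\to0$ at infinity. So (MP), with $X=F\partial_{y_k}+2C_1\partial_w$ and $h=-C_1(a+1)$, gives $\operatorname{Re}(FV_{y_k})\le C_1N_s$ in $S$. Let $\varepsilon\to0$, take $t=0$ and vary $\theta$. We obtain
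$$
|\nabla_yV|\le C\sqrt{1+s}\;N_s. \tag{5.2}
$$

**Step 2: linear growth.** Let $s\ge1$ and $|y|^2\le s/2$. By (5.1) and (5.2), $|\nabla_y\log N|\le C/\sqrt s$. Hence $N(y,s)\le CN(0,s)\le Cs$. At an arbitrary point of $S$ we conclude that
$$
Q-V\le N(y,s)\le N(y,2s+1)\le C_2(1+s).
$$

**Step 3: $V_s$ is bounded.** Fix $y_0$. The function $\ell=d+|y-y_0|^2$ is nonnegative and pluriharmonic, and $\ell\ge(1+s)/2$ for large $s$. So the psh function
$$
Q-2C_2\ell-\varepsilon\log|1+w|
$$
is at most $V$ on $\partial S$ and outside a compact set. By maximality it is at most $V$ in $S$. Let $\varepsilon\to0$ and take $y=y_0$. This gives $V\ge Q-2C_2d$. Thus $V_s\ge-2C_2$ on $\partial S$, and by convexity everywhere. Now (5.2) gives $|\nabla_yV|\le C\sqrt{1+s}$.

**Step 4: invariance.** For $\xi\in\mathbb C^m$ let
$$
X=\sum\xi_k\partial_{y_k}+2\Big(\sum y_k\bar\xi_k\Big)\partial_w .
$$
Then $\operatorname{Re}Xd=0$, and $\operatorname{Re}XQ$ is pluriharmonic. The function $\operatorname{Re}X(V-Q)$ vanishes on $\partial S$, and by Step 3 it is $O(\sqrt{1+s})$. Since $\operatorname{Re}(1+w)^{3/4}\ge c|1+w|^{3/4}$, (MP) gives
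$$
\pm\operatorname{Re}X(V-Q)\le\varepsilon\operatorname{Re}(1+w)^{3/4}\qquad\text{for all }\varepsilon>0 .
$$
So $\operatorname{Re}X(V-Q)=0$ for every $\xi$. Together with $V_t=0$, this says that $V-Q$ depends only on $d$. It is nonnegative because $V(0,s)\ge0$. ∎

## 6. Proof of Theorem 1

Suppose that $M$ has no controlled bound. Then there is a sequence of smooth problems, with uniform bounds on the data, along which $M\to\infty$. We suppress the index of the sequence and pass to subsequences freely.

By Lemma 4, and since $\mu_k\le C$, there are boundary points at which, in normal coordinates,
$$
u_{w\bar w}(0)\ge cM .
$$
On the other hand, expanding the determinant gives
$$
u_{w\bar w}(0)=\frac{f(0)}{\mu_1\cdots\mu_{n-1}}+\sum_{j<n}\frac{|u_{j\bar w}(0)|^2}{\mu_j}.
$$
The first term is bounded by Lemma 6. So we reach a contradiction once we show that
$$
|u_{j\bar w}(0)|^2=o(M\mu_j)\qquad(j=1,\dots,n-1). \tag{6.1}
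$$

### The rescaling at level $j$

Put
$$
\mu=\mu_j,\qquad\delta=\delta_j=\mu_j/M,\qquad p_k=\min(1,\mu/\mu_k),\qquad q_k=\min(1,\mu_k/\mu).
$$
Then $p_k+q_k\ge1$ and $p_j=1$. We may assume that $p_k\to p_k^\infty$ and $q_k\to q_k^\infty$. Define
$$
A_j(z',w)=\big(\sqrt{\delta p_1}\,z_1,\dots,\sqrt{\delta p_{n-1}}\,z_{n-1},\ \delta w\big),
$$
$$
\hat u=\frac{u\circ A_j}{\mu\delta},\qquad\hat\phi=\frac{\phi\circ A_j}{\mu\delta},\qquad\hat\rho=\frac{\rho\circ A_j}{\delta}.
$$
Other objects formed from $\hat u,\hat\phi,\hat\rho$ also carry hats. Let $\hat\Omega_R=\{s>\hat\rho\}\cap B_R$. We prove the following statement by induction on $j$.

> $(S_j)$ There are numbers $\varepsilon\to0$ such that, at level $j$, $\ |\hat\sigma^\alpha|\le\varepsilon(|\hat u|+|w|)$ in $\hat\Omega_1$ for all $\alpha$.

This implies (6.1). Indeed, restrict to the $s$-axis, divide by $s$ and let $s\to0$. We get $|\hat u_{x_\alpha s}(0)|\le\varepsilon$. Also $\hat u_{jt}(0)=\hat\phi_{jt}(0)=0$. Hence
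$$
\frac{u_{j\bar w}(0)}{\sqrt{M\mu_j}}=\hat u_{j\bar w}(0)\to0 .
$$

Fix $j$ and assume $(S_k)$ for all $k<j$. For $j=1$ nothing is assumed. Below, $R\ge1$ is fixed, $C$ is independent of $R$, and each inequality holds far enough along the sequence.

### Step 1: the rescaled data

An $O_4$ function composed with $A_j$ is $O(\delta^2)$ in $C^4_{\rm loc}$, and $\delta^2/(\mu\delta)=1/M$. By Lemma 7,
$$
|P\circ A_j|/(\mu\delta)\le CM^{-1/2}|z'|^3 .
$$
Hence, in $C^4_{\rm loc}$,
$$
\hat\rho\to\rho_\infty=\sum p_k^\infty|z_k|^2,\qquad\hat\phi\to\phi_\infty=\sum q_k^\infty|z_k|^2. \tag{6.2}
$$
In particular the quantity $\hat e$ in (3.3) tends to $0$ locally uniformly.

The rescaled equation is $\det(\hat u_{a\bar b})=\hat f=G^{n-1}/M$, where
$$
G=\frac{g\circ A_j}\gamma,\qquad\gamma=\Big(\prod_k\max(\mu,\mu_k)\Big)^{1/(n-1)}\ge\mu\ge\delta .
$$
Lemma 6 gives $g(0)\le C\gamma$. By (3.1) and Taylor's formula,
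$$
g\circ A_j\le g(0)+C_R\big(\sqrt{\delta g(0)}+\delta\big)\quad\text{in }\hat\Omega_R .
$$
So $G\le C_R$ and $\hat f\to0$. Also $|\hat D_\alpha\log\hat f|\le CG^{-1/2}$ by (3.1), while
$$
\hat{\mathcal T}\ge\hat f^{-1/n}\ge c_RM^{1/n}G^{-1/2}.
$$
Thus, uniformly in $\hat\Omega_R$,
$$
1+|\hat D_\alpha\log\hat f|=o(1)\,\hat{\mathcal T}. \tag{6.3}
$$

### Step 2: compactness

The bound $u_{w\bar w}\le CM$ and Lemma 5 become
$$
\hat u_{w\bar w}\le C,\qquad|\hat\sigma|\le C\hat d/M,\qquad|\hat\nu_t|\le C/M,\qquad|\hat u_s-\hat\nu|\le C\hat d. \tag{6.4}
$$
On the boundary, for $|x|\le R$, the Cauchy–Schwarz inequality and (3.5) give
$$
|\hat Z_k\hat u_{\bar w}|^2\le\hat u_{w\bar w}\,\hat u[k,k]\le C(1+|\hat\nu|).
$$
By (3.2), $2\hat u_{\bar w}=(1-i\hat\rho_t)\hat\nu+i\hat\phi_t$ on the boundary. Apply the tangential field $\hat Z_k$ to this identity and use (6.2) and (6.4). We find
$$
|\nabla\hat\nu|\le C\sqrt{1+|\hat\nu|}+o(1)(1+|\hat\nu|)\qquad(|x|\le R).
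$$
Since $\hat\nu(0)=0$, integration along rays gives $|\hat\nu|\le CR^2$. By (6.4), $|\hat u_s|\le CR^2$ and $|\hat u|\le CR^3$ in $\hat\Omega_R$.

Multiplying Proposition 8 by $p_k/\mu$ now gives
$$
\hat u_{k\bar k}\le C\big(q_k+|\hat\phi_{k\bar k}|+|\hat u_s|+s\big)\le CR^2 .
$$
So $0\le\Delta\hat u\le CR^2$ in $\hat\Omega_R$.

The graphs $\{s=\hat\rho\}$ are convex with uniformly bounded curvature, and $\|\hat\phi\|_{C^2(B_R)}\le CR^2$. Apply the interior and boundary $W^{2,q}$ estimates for the Laplacian [GT, Theorems 9.11 and 9.13] on balls of fixed radius. They give
$$
\|\hat u\|_{C^{1,1/2}(\hat\Omega_R)}\le CR^3 .
$$

Thus, in the charts $(x,\hat d)$, a subsequence of $\hat u$ converges in $C^1_{\rm loc}$ up to the boundary. The limit $V$ is $C^1$ on $\{s\ge\rho_\infty\}$ and psh in the interior. It equals $\phi_\infty$ on the boundary, and
$$
\nabla V(0)=0,\qquad|\nabla V|\le C(1+|z|)^3 .
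$$
Its Monge–Ampère measure vanishes because $\hat f\to0$ [BT]. It is independent of $t$ because $\hat\sigma\to0$.

### Step 3: identifying the limit

Let $I=\{k:p_k^\infty=0\}$. For $k\in I$ we have $k<j$, $q_k=1$ and $p_k=\delta_j/\delta_k\to0$. Let $x_\alpha$ be $\operatorname{Re}z_k$ or $\operatorname{Im}z_k$. In the unscaled coordinates, $(S_k)$ says that
$$
|\sigma^\alpha|\le\varepsilon\,\delta_k^{-1/2}(|u|+\mu_k|w|)\quad\text{in }\Omega_0\cap A_k(B_1).
$$
The diagonal entries of $A_k^{-1}A_j$ are at most $\sqrt{p_k}$. So eventually $A_j(B_R)\subset A_k(B_1)$. At level $j$ the last inequality reads
$$
|\hat\sigma^\alpha|\le\varepsilon\,(p_k|\hat u|+|w|)\to0\quad\text{in }\hat\Omega_R .
$$
Therefore
$$
V=\sum_{k\in I}|z_k|^2+V',
$$
where $V'$ is a psh function of $w$ and the $z_k$ with $k\notin I$. Note that $j\notin I$.

The Monge–Ampère measure of $V$ is a positive multiple of the product of that of $V'$ with Lebesgue measure in the variables $z_k$, $k\in I$. So $V'$ is maximal. Apply Theorem 9 to $V'$ in the variables $y_k=\sqrt{p_k^\infty}\,z_k$, $k\notin I$. It shows that $V-\phi_\infty$ is a nonnegative function of $s-\rho_\infty$. Hence
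$$
V\ge\phi_\infty,\qquad\sup_{\hat\Omega_1}|\hat\sigma^\alpha|\to0\quad\text{for every }\alpha. \tag{6.5}
$$

### Step 4: a barrier

In $\hat\Omega_1$ let
$$
B=\hat u+3s-\operatorname{Re}(w^2)-\tfrac12|z|^2 .
$$
By (6.3), $\hat LB=n-\hat{\mathcal T}/2\le-\hat{\mathcal T}/4$.

Since $0\le s\le1$, we have $2s-\operatorname{Re}(w^2)\ge|w|^2$. Thus
$$
B\ge(\hat u+s-|z'|^2)+\tfrac12|z|^2 .
$$
By (6.5), $V+s\ge\phi_\infty+\rho_\infty\ge|z'|^2$. So $B\ge1/4$ on the spherical part of $\partial\hat\Omega_1$. On the graph part, (6.2) gives
$$
\hat u+s=\hat\phi+\hat\rho\ge|z'|^2-o(1)|x|^2,
$$
because $\hat\phi$ and $\hat\rho$ vanish at $0$ together with their gradients. So $B\ge0$ there.

By (3.3), (6.2) and (6.3),
$$
|\hat L\hat\sigma^\alpha|\le o(1)\hat{\mathcal T}+C\hat{\mathcal T}^{1/2}\|\partial\hat\sigma\|\quad\text{in }\hat\Omega_1 ,
$$
where the norm is taken with respect to $\hat u$. Put $W=\pm\hat\sigma^\alpha+M\hat\sigma^2$. Since $M|\hat\sigma|\le C$ by (6.4),
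$$
\hat LW\ge2M\|\partial\hat\sigma\|^2-C\hat{\mathcal T}^{1/2}\|\partial\hat\sigma\|-o(1)\hat{\mathcal T}\ge-o(1)\hat{\mathcal T}.
$$
The function $W$ vanishes on the graph part of $\partial\hat\Omega_1$. It tends to $0$ uniformly by (6.4) and (6.5). The maximum principle therefore gives $W\le\varepsilon B$ with $\varepsilon\to0$. As $B\le4(|\hat u|+|w|)$, this proves $(S_j)$.

The induction is complete. So (6.1) holds, which is the desired contradiction, and $M\le C$.

Finally, in normal coordinates at any boundary point, Lemma 5 now gives $|\nabla\nu|\le C$ and $|u_s|\le C|z|$. Also
$$
|u_{x_\alpha}|=|\sigma^\alpha+\phi_{x_\alpha}-\rho_{x_\alpha}u_s|\le C|z| .
$$
This proves (1.2) and completes the proof of Theorem 1. ∎

## 7. The exponent is optimal

We check that the example of Wang and Pliś [W, Pl] violates the Laplacian bound itself.

Let $a>1/(n-1)$, let $\Omega$ be the unit ball and let $\varphi=0$. Take a smooth $\chi\ge0$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Define $f$ by
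$$
f^a=|z'|^{2m+1}\chi\big(|z_n|^2/|z'|^{2m}\big),
$$
with $f=0$ on $\{z'=0\}$. Then $f^a\in C^2(\overline\Omega)$. Choose $m$ so large that
$$
\theta:=\frac1n\Big(\frac{2m+1}a+2n-2+2m\Big)<2m .
$$
By uniqueness, the solution is a function $u(r,\tau)$ of $r=|z'|$ and $\tau=|z_n|$. It is nondecreasing in each variable, and $u(0)<0$.

Suppose that $\Delta u\le C$. Then $u(r,\tau)\le u(r,0)+C\tau^2$. Consider the ellipsoid centred at $(3r/4,0,\dots,0)$ with semi-axes $r/4$ in $z'$ and $\frac12(r/2)^m$ in $z_n$. On it, $f\ge cr^{(2m+1)/a}$. Comparison with a quadratic function shows that $u$ oscillates there by at least $cr^\theta$. Hence, for small $r$,
$$
u(r,0)-u(0)\ge cr^\theta-Cr^{2m}\ge c'r^\theta. \tag{7.1}
$$

For small $\varepsilon>0$, the set where $u-\varepsilon\log|z_n|$ attains its minimum is a compact subset of $\Omega\setminus\{z_n=0\}$. It meets $\operatorname{supp}f$, because $u$ is maximal off $\operatorname{supp}f$. At a common point we have $0<\tau\le r^m$, and
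$$
u(r,0)\le u(r,\tau)\le u(0,\tau)\le u(0)+Cr^{2m}. \tag{7.2}
$$
Moreover $u(r,\tau)\le u(0,\varepsilon)-\varepsilon\log\varepsilon\to u(0)$ as $\varepsilon\to0$. So $r\to0$ by (7.1) and monotonicity. Then (7.2) contradicts (7.1). Hence $\Delta u$ is unbounded.

## References

- **[B]** Z. Błocki, Regularity of the degenerate Monge–Ampère equation on compact Kähler manifolds, *Math. Z.* 244 (2003).
- **[BT]** E. Bedford, B. A. Taylor, The Dirichlet problem for a complex Monge–Ampère equation, *Invent. Math.* 37 (1976).
- **[CKNS]** L. Caffarelli, J. J. Kohn, L. Nirenberg, J. Spruck, The Dirichlet problem for nonlinear second-order elliptic equations II, *Comm. Pure Appl. Math.* 38 (1985).
- **[DK]** S. Dinew, S. Kołodziej, Liouville and Calabi–Yau type theorems for complex Hessian equations, *Amer. J. Math.* 139 (2017).
- **[DP1]** S. Dinew, S. Pliś, An analytic proof of the Krylov estimates for the complex Monge–Ampère equation and applications, arXiv:1706.07392.
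- **[DP2]** S. Dinew, S. Pliś, A priori estimates for the complex Monge–Ampère equation after Krylov, arXiv:2507.21729.
- **[DPZ]** S. Dinew, S. Pliś, X. Zhang, Regularity of degenerate Hessian equations, arXiv:1805.05761.
- **[G]** P. Guan, $C^2$ a priori estimates for degenerate Monge–Ampère equations, *Duke Math. J.* 86 (1997).
- **[GT]** D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer.
- **[GTW]** P. Guan, N. S. Trudinger, X.-J. Wang, On the Dirichlet problem for degenerate Monge–Ampère equations, *Acta Math.* 182 (1999).
- **[JJ]** H. Jiao, Y. Jiao, The Pogorelov estimates for degenerate curvature equations, arXiv preprint, July 2022.
- **[K]** N. V. Krylov, Smoothness of the payoff function for a controllable diffusion process in a domain, *Math. USSR-Izv.* 34 (1990).
- **[L]** Y. Lyu, On the Dirichlet problem for the degenerate 2-Hessian equation, arXiv:2610.06853.
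- **[Pi]** S. Picard, A priori estimates of the degenerate Monge–Ampère equation on Kähler manifolds of non-negative bisectional curvature, *Math. Res. Lett.* 20 (2013).
- **[Pl]** S. Pliś, A counterexample to the regularity of the degenerate complex Monge–Ampère equation, *Ann. Polon. Math.* 86 (2005).
- **[T]** N. S. Trudinger, On the Dirichlet problem for Hessian equations, *Acta Math.* 175 (1995).
- **[W]** X.-J. Wang, Some counterexamples to the regularity of Monge–Ampère equations, *Proc. Amer. Math. Soc.* 123 (1995).
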